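\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\BB}{{\mathfrak B}}
\newcommand{\iy}{\infty}
\newcommand{\vep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\sa}{\sigma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Constants in Multivariate Inequalities]
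{Sharp Constants in Polynomial Inequalities of Different Metrics
on Regular Compact Sets and Smooth Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sharp constants, Markov-Bernstein-Nikolskii type inequality,
entire functions of exponential type, Baran metric, Christoffel function.}
\subjclass[2010]{Primary 41A17, 41A63, Secondary 32U35, 42C05}

\begin{abstract}
Let $K\subset\R^m$ be a regular compact set, not necessarily convex or
symmetric. At every interior point $x$ of $K$ and for every $p\in(0,\iy]$,
the normalized sharp Markov-Bernstein-Nikolskii constants for polynomials
on $K$ are shown to converge to the constant for entire functions with the
spectrum in the dual unit ball of the Baran metric at $x$. Bulk
universality on $K$ and a conjecture of Baran follow. We also prove that
the normalized sharp Nikolskii constant of any bounded $C^2$ domain has a
limit, and we identify this limit.
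\end{abstract}
\maketitle

\section{Introduction}\label{S1}
\noindent
Ganzburg \cite{G3} found the limit of the sharp Markov-Bernstein-Nikolskii
constants for algebraic polynomials at the center of a symmetric convex
body. In this paper we remove the symmetry, the convexity, and the
restriction to the center. We then carry the method to the boundary and
answer, for all $C^2$ domains, the question left open in
\cite[Remark 1.8]{G3}.
\vspace{.12in}\\
\textbf{Notation.}
For $z,\zeta\in\CC^m=\R^m+i\R^m$ we write $z\cdot\zeta:=\sum_jz_j\zeta_j$
and $z=(z',z_m)$; $|z|$ is the Euclidean norm, and $e_1,\ldots,e_m$ are the
coordinate vectors. The symbol $\BB^m(r):=\{x\in\R^m:|x|\le r\}$ always
stands for a real ball, and $|\cdot|_m$ is the volume. For a compact set
$K$ put $\|F\|_K:=\max_K|F|$. For $\nu\in\{0,1\}$ and $p\in(0,\iy)$ put
\[
\|f\|_{p,\nu}:=\Big(\int_{\R^m}|f(x)|^p|x_m|^\nu dx\Big)^{1/p},\qquad
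\|f\|_{\iy,\nu}:=\sup_{\R^m}|f|,
\]
and omit the index $\nu$ if $\nu=0$. Convergence of entire functions means
uniform convergence on compact subsets of $\CC^m$. The letters $C,c$ denote
positive constants that may change from line to line.

A \emph{symmetric body} is a compact convex set $V=-V\subset\R^m$ with
nonempty interior. We set $\|z\|_V^*:=\sup_{t\in V}|t\cdot z|$, $z\in\CC^m$.

\begin{definition}\label{D1.1}
The class $B_V$ consists of the entire functions $f$ such that
$|f(z)|\le C(\vep,f)\exp((1+\vep)\|z\|_V^*)$ on $\CC^m$ for each $\vep>0$.
\end{definition}

Fix a convex body $S\subset\R^m$ that is symmetric about every coordinate
hyperplane. For real $a\ge0$, let $\PP_{aS}$ be the complex span of the
monomials $z^\beta$, $\beta\in aS\cap\Z^m_+$. The principal case is the
octahedron $S=O^m:=\{t:\sum_j|t_j|\le1\}$, which gives the space $\PP_a$ of
polynomials of total degree at most $a$. For a compact set $K\subset\R^m$,
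let
\begin{equation}\label{E1.1}
g_{K,S}(z):=\sup\left\{a^{-1}\log|P(z)|:\ a>0,\ P\in\PP_{aS},\
\|P\|_K\le1\right\}.
\end{equation}
Thus $g_K:=g_{K,O^m}$ is the Siciak extremal function.

\begin{definition}\label{D1.2}
The set $K$ is \emph{regular} if $g_K(z)\to0$ as $\dist(z,K)\to0$,
$z\in\CC^m$. Given $p\in(0,\iy)$, a finite Borel measure $\mu$ on $K$ is a
\emph{Bernstein-Markov measure} if for each $\vep>0$,
\[
\|P\|_K\le C(\vep)e^{\vep a}\|P\|_{L_p(\mu)},\qquad P\in\PP_a,\quad a\ge0.
\]
\end{definition}

A convex body is regular \cite[Sect. 5.3]{K1991}, and the Lebesgue measure
on it is Bernstein-Markov by the Nikolskii inequality quoted in
\cite[Remark 1.8]{G3}. Both properties pass, with the same constants, to any
compact union of congruent convex bodies. In particular, they hold for the
closure of every bounded Lipschitz domain.
\vspace{.12in}\\
\textbf{Markov-Bernstein-Nikolskii Type Inequalities.}
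Let $D_N=\sum_{|\alpha|=N}b_\alpha D^\alpha\ne0$ be a homogeneous
differential operator of order $N\ge0$ with constant complex coefficients.
We study the constants
\begin{align}
M_{p,D_N,a}(x)&:=a^{-N-m/p}\sup_{P\in\PP_{aS}\setminus\{0\}}
\frac{|D_N(P)(x)|}{\|P\|_{L_p(\mu)}},\label{E1.2}\\
E_{p,D_N,m,V}&:=\sup_{f\in(B_V\cap L_p(\R^m))\setminus\{0\}}
\frac{\|D_N(f)\|_\iy}{\|f\|_p},\label{E1.3}
\end{align}
where $p\in(0,\iy]$. For $p=\iy$ the denominator in \eqref{E1.2} is
$\|P\|_K$, and no measure is involved.

Limit relations between such constants were obtained on the circle by Levin
and Lubinsky \cite{LL2015} and by Ganzburg and Tikhonov \cite{GT2017}, on an
interval by Ganzburg \cite{G2017}, and on the sphere by Dai, Gorbachev, and
Tikhonov \cite{DGT2020}; see the survey \cite{Go}. The main theorem of
\cite{G3} states that
\begin{equation}\label{E1.4}
\lim_{n\to\iy}M_{p,D_N,n}(0)=E_{p,D_N,m,V},\qquad p\in(0,\iy],
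\end{equation}
if $K$ is the polar $V^*$ of a symmetric body $V$, $S=O^m$, and $\mu$ is the
Lebesgue measure. In \cite{G5} the same relation was proved for
$K=[-1,1]^m$ and $V=S$.

For $p=2$ and $N=0$, \eqref{E1.2} is a problem on Christoffel functions. It
was treated on general subsets of the line by Totik \cite{T2000}, and on the
ball and the simplex by Kro\'o and Lubinsky \cite{KL2013a}, who built on
kernel formulas of Xu. The closest result to ours is a recent theorem of
Huang \cite{H2026}. It gives, for $p=2$ and $S=O^m$, the scaling limit of
the reproducing kernel at every interior point of a \emph{centrally
symmetric convex} body. That proof uses the Lundin-Baran formula for $g_K$
and products of Chebyshev ridge polynomials, and so it depends on both the
symmetry and the convexity.

Less is known about the global Nikolskii constant of a smooth domain,
\[
\NN_{p,n}(\Omega):=n^{-(m+1)/p}\sup_{P\in\PP_n\setminus\{0\}}
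\frac{\|P\|_\Omega}{\|P\|_{L_p(\Omega)}},\qquad p\in(0,\iy).
\]
The existence of its limit for $m>1$ is posed as an open question in
\cite[Remark 1.8]{G3}. In \cite{G6} Ganzburg settled the case of the ball
for $p\ge1$ (and that of the cube, where the normalization is different) and
listed other domains as open. For $p=2$ on the ball see also \cite{KL2013b}.
\vspace{.12in}\\
\textbf{Main Results and Remarks.}
We describe the limiting spectrum by means of the polynomials that peak at a
given interior point $x$ of $K$. Let
\begin{equation}\label{E1.5}
\begin{split}
\Theta(x):=\{t\in\R^m:\ &P(x)=\|P\|_K=1\text{ and }\nabla P(x)=iat\\
&\text{for some }a>0\text{ and }P\in\PP_{aS}\},
\end{split}
\end{equation}
and let $V(x)$ be the closed convex hull of $\Theta(x)$.

\begin{theorem}\label{T1.3}
Let $K\subset\R^m$ be a regular compact set, and let $U\subset K$ be open in
$\R^m$.\\
(a) For $x\in U$, the set $V(x)$ is a symmetric body that depends
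continuously on $x$, and
\begin{equation}\label{E1.6}
\lim_{\tau\to0+}\tau^{-1}g_{K,S}(x+i\tau y)=\|y\|^*_{V(x)},\qquad y\in\R^m.
\end{equation}
(b) Let $p\in(0,\iy]$. If $p<\iy$, let $\mu$ be a Bernstein-Markov measure
on $K$ whose restriction to $U$ has a positive continuous density $w$; if
$p=\iy$, put $w=1$. Then
\begin{equation}\label{E1.7}
\lim_{a\to\iy}M_{p,D_N,a}(x)=w(x)^{-1/p}E_{p,D_N,m,V(x)}
\end{equation}
uniformly on compact subsets of $U$. Moreover, if $P_a$ are suitably
normalized extremal polynomials in \eqref{E1.2}, then $P_a(x+\cdot/a)$
converges along a sequence $a\to\iy$ to an extremal function for
$E_{p,D_N,m,V(x)}$.
\end{theorem}

For $S=O^m$ the left-hand side of \eqref{E1.6} is called the \emph{Baran
metric}. The first corollary extends Huang's theorem to all regular sets.

\begin{corollary}\label{C1.4}
Under the assumptions of Theorem \ref{T1.3} with $p=2$, the reproducing
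kernel $\KK_a$ of $\PP_{aS}$ in $L_2(\mu)$ satisfies
\[
\lim_{a\to\iy}a^{-m}\KK_a\Big(x+\frac ua,\,x+\frac va\Big)
=\frac1{(2\pi)^mw(x)}\int_{V(x)}e^{it\cdot(u-v)}dt
\]
uniformly for $x$ in compact subsets of $U$ and $u,v$ in bounded subsets of
$\R^m$.
\end{corollary}

Next, let $\Gamma(x)$ be the convex hull of the vectors
\[
\frac{\nabla P(x)}{n\sqrt{\|P\|_K^2-P(x)^2}},\qquad
n\in\N,\quad P\in\PP_n\text{ real},\quad|P(x)|<\|P\|_K.
\]
Baran \cite{B1995} showed that the equilibrium measure $(dd^cg_K)^m$ of a
symmetric body has the density $m!\,|\Gamma(x)|_m$, and he conjectured this
for all convex bodies (see also \cite[Sect. 4]{R2005}).

\begin{corollary}\label{C1.5}
Let $S=O^m$. At every interior point $x$ of a regular compact set
$K\subset\R^m$, the closure of $\Gamma(x)$ is $V(x)$. Consequently, Baran's
conjecture is true.
\end{corollary}

We turn to the boundary. A \emph{$C^2$ domain} is a nonempty compact set
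$\Omega\subset\R^m$, $m\ge2$, with the following property. For each
$x\in\partial\Omega$ there are Cartesian coordinates with the origin at $x$
in which $\Omega$ is given near $x$ by $z_m\ge\phi(z')$, where $\phi\in C^2$
and $\phi(z')=q(z')+o(|z'|^2)$ for a quadratic form $q$. No condition is
imposed on the signature of $q$. In these coordinates put
\[
\Phi_x(\zeta):=\left(\zeta',\,q(\zeta')+\zeta_m^2\right),\qquad\zeta\in\CC^m.
\]
For a symmetric body $W$ and $p\in(0,\iy)$, let
\[
\widetilde E_p(W):=\sup\left\{\|f\|_\iy:\ f\in B_W\cap L_\iy(\R^m),\
f\text{ is even in }z_m,\ \|f\|_{p,1}\le1\right\}.
\]

\begin{theorem}\label{T1.6}
Let $\Omega$ be a $C^2$ domain. For each $x\in\partial\Omega$ there is a
symmetric body $W(x)$ such that
\begin{equation}\label{E1.8}
\lim_{\tau\to0+}\tau^{-1}g_\Omega(\Phi_x(i\tau y))=\|y\|^*_{W(x)},
\qquad y\in\R^m,
\end{equation}
and for every $p\in(0,\iy)$,
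\begin{equation}\label{E1.9}
\lim_{n\to\iy}\NN_{p,n}(\Omega)
=\max_{x\in\partial\Omega}\widetilde E_p(W(x))\in(0,\iy).
\end{equation}
\end{theorem}

\begin{remark}\label{R1.7}
Let $K$ be a convex body and $S=O^m$. In this case the limit in \eqref{E1.6}
was known to exist and to be continuous; see Bedford and Taylor \cite{BT1986}
for symmetric bodies and Burns, Levenberg, Ma'u, and R\'ev\'esz \cite{BLMR}
in general. What Theorem \ref{T1.3} (a) adds here is the description by
\eqref{E1.5}. By \cite{BLMR}, $1/\|y\|^*_{V(x)}$ is the largest $b$ for which
some ellipse $\theta\mapsto x+v(\cos\theta-1)+by\sin\theta$, $v\in\R^m$, lies
in $K$. For $K=V^*$ this equals
$\min_{t\in V}\sqrt{1-(t\cdot x)^2}/|t\cdot y|$. Hence $V(0)=V$, and
\eqref{E1.4} is a special case of \eqref{E1.7}.
\end{remark}

\begin{remark}\label{R1.8}
Regularity cannot be omitted from Theorem \ref{T1.3}. Take $p=\iy$, $S=O^2$,
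$x=0$, and $K=\BB^2(1)\cup([-2,2]\times\{0\})$, and suppose that
\eqref{E1.4} holds for all $D_N$ with some symmetric body $V$. Bernstein's
inequality on $[-2,2]$ forces $|t_1|\le1/2$ on $V$. For the operator
$\partial_1^N\partial_2$ the limit is then at most $C2^{-N}$. On the other
hand, the product $T_k(x_1)T_l(x_2)$ of Chebyshev polynomials with odd $l$ is
bounded by $1$ on $K$. Taking $k\sim3n/4$, $l\sim n/4$, and $k-N$ even, we
find that the limit is at least $(3/4)^N/4$. This is impossible for large
$N$.
\end{remark}

\begin{remark}\label{R1.9}
For $\Omega=\BB^m(1)$, Lundin's formula
$\cosh(2g_\Omega(z))=|z|^2+|z\cdot z-1|$ (see \cite{BLMR}) gives
$\|y\|^*_{W(x)}=(|y'|^2+2y_m^2)^{1/2}$. So the limit in \eqref{E1.9} is
$2^{1/p}\widetilde E_p(\BB^m(1))$, also in the range $p<1$ that \cite{G6}
does not cover. We obtain no rate of convergence in \eqref{E1.7} or
\eqref{E1.9}, and we do not treat the global constant of domains with
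corners.
\end{remark}

\begin{remark}\label{R1.10}
As in \cite{G3,G5,H2026}, one inequality in \eqref{E1.7} comes from
compactness and the other from polynomial approximation of entire functions.
Adding frequencies by multiplying polynomials is also a feature of
\cite{H2026}. Other borrowed tools are localization by fast decreasing
polynomials (cf. \cite{T2000,KL2013a}), Jackson's proof of the inequality of
different metrics (see \cite{Go}), and Levitan's periodization. The map
$\Phi_x$ imitates the classical passage from a ball to a sphere. The main
new step is Lemma \ref{L2.3} (c), which produces peak polynomials without
any formula for $g_K$.
\end{remark}

Section \ref{S2} collects the lemmas. Theorem \ref{T1.3} and its corollaries
are proved in Section \ref{S3}, and Theorem \ref{T1.6} in Section \ref{S4}.

\section{Properties of Entire Functions and Polynomials}\label{S2}
\noindent
We begin with standard facts. Put $\varphi(z):=\prod_{j=1}^m(\sin z_j)/z_j$,
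so that $|\varphi(x)|\le\min\{1,\sqrt m/|x|\}$ on $\R^m$. Note also that
\begin{equation}\label{E2.1}
\int_{x+\BB^m(\rho)}|u_m|^\nu du\ge c(m)\rho^{m+\nu},\qquad
x\in\R^m,\quad\rho>0,\quad\nu\in\{0,1\}.
\end{equation}

\begin{lemma}\label{L2.1}
Let $V$ be a symmetric body and $p\in(0,\iy)$.\\
(a) $B_V\cap L_p(\R^m)\subset L_\iy(\R^m)$. The space $B_V\cap L_2(\R^m)$
consists of the Fourier transforms of the functions from $L_2(V)$.\\
(b) If $f\in B_V\cap L_\iy(\R^m)$, then
$|f(x+iy)|\le\|f\|_\iy\exp(\|y\|_V^*)$ for $x,y\in\R^m$.\\
(c) The constant $\widetilde E_p(V)$ is positive, finite, and nondecreasing
in $V$, and $\widetilde E_p(bV)=b^{(m+1)/p}\widetilde E_p(V)$ for $b>0$.
\end{lemma}
\begin{proof}
For (a) see \cite[Lemma 2.1 (c)]{G3} and \cite[Ch. III, Theorem 4.9]{SW1971}.
Statement (b) is the Phragm\'en-Lindel\"of estimate for the univariate
function $\zeta\mapsto f(x+\zeta y)$, whose type is at most $\|y\|_V^*$. By
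(b) and Cauchy's estimate, $|\nabla f|\le C\|f\|_\iy$ on $\R^m$. Hence
$|f|\ge\|f\|_\iy/4$ on a ball whose radius depends only on $V$, and
\eqref{E2.1} gives $\widetilde E_p(V)<\iy$. The functions $\varphi^d(\de z)$
with large $d$ and small $\de$ show positivity. The rest of (c) follows by
inclusion and dilation.
\end{proof}

At a boundary point we will need a set that is not real and polynomial
spaces other than $\PP_{aS}$. So the next three lemmas are proved in the
following setting. Let $K\subset\CC^m$ be compact, and let
$\A=\{\A_a\}_{a\ge0}$ be a nondecreasing family of complex linear spaces of
polynomials. Define $g$ by \eqref{E1.1} with $\A_a$ in place of $\PP_{aS}$.

\begin{definition}\label{D2.2}
The pair $(\A,K)$ is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] $\A_a\A_b\subseteq\A_{a+b}$, each $\A_a$ is invariant under
complex translations, and $\PP_{a/\kappa}\subseteq\A_a\subseteq\PP_{\kappa a}$
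for a constant $\kappa\ge1$.
\item[(A2)] $K$ is invariant under $z\mapsto\bar z$, and each $\A_a$ is
invariant under conjugation of coefficients.
\item[(A3)] $\omega(\rho):=\sup\{g(z):\dist(z,K)\le\rho\}\to0$ as $\rho\to0$.
\item[(A4)] $\{z\in K:|z|\le2r\}=\BB^m(2r)$ for some $r>0$, and there is a
polynomial $G$ with real coefficients such that $G(0)=1$ and $|G|<1$ on
$K\setminus\{0\}$.
\end{itemize}
\end{definition}

Fix an admissible pair and a number $\la>0$ with $G\in\A_\la$. Clearly,
$g\ge0$, $\nabla G(0)=0$, and
\begin{equation}\label{E2.2}
|P(z)|\le e^{ag(z)}\|P\|_K,\qquad P\in\A_a,\quad z\in\CC^m.
\end{equation}
By compactness, for each $\sa>0$ there is $\eta(\sa)>0$ such that
\begin{equation}\label{E2.3}
|G(z)|\le e^{-\eta(\sa)}\qquad\text{if }|z|\ge\sa\text{ and }
\dist(z,K)\le\eta(\sa).
\end{equation}
Bernstein's inequality at the midpoint of a segment gives
\begin{equation}\label{E2.4}
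|y\cdot\nabla P(\xi)|\le(\kappa a/r)|y|\,\|P\|_K,\qquad
P\in\A_a,\quad\xi\in\BB^m(r),\quad y\in\R^m.
\end{equation}
For $\xi\in\BB^m(r)$, define $\Theta(\xi)$ and $V(\xi)$ as in \eqref{E1.5}
with $\A_a$ in place of $\PP_{aS}$. In Lemmas \ref{L2.3}--\ref{L2.5} we
write $V:=V(0)$.

\begin{lemma}\label{L2.3}
(a) Each $V(\xi)$ is compact, and $V$ is a symmetric body.\\
(b) $\liminf_{\tau\to0+}\tau^{-1}g(\xi+i\tau y)\ge\|y\|^*_{V(\xi)}$ for
$\xi\in\BB^m(r)$ and $y\in\R^m$.\\
(c) For each $\vep>0$ there is $\de\in(0,r)$ such that
\[
g(\xi+iy)\le(1+\vep)\|y\|^*_{V(x)},\qquad\xi,x,y\in\BB^m(\de).
\]
In particular, $\tau^{-1}g(i\tau y)\to\|y\|_V^*$ as $\tau\to0+$.
\end{lemma}
\begin{proof}
(a) The set $\Theta(\xi)$ contains $0$, is symmetric by (A2), and is bounded
by \eqref{E2.4}. For $v\in[-1,1]$ we have $|1+iv-v^2|^2=1-v^2+v^4\le1$.
Together with (A4) and \eqref{E2.3}, this shows that
$(1+i\theta z_j-\theta^2z_j^2)G(z)$ is bounded by $1$ on $K$ for small
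$\theta>0$. So $\Theta(0)$ contains a positive multiple of each $e_j$.

(b) If $t\in\Theta(\xi)$ corresponds to $P\in\A_a$, then
\[
g(\xi+i\tau y)\ge a^{-1}\log|P(\xi+i\tau y)|=-\tau\,t\cdot y+O(\tau^2).
\]
It remains to use the symmetry of $\Theta(\xi)$.

(c) Put $\beta:=\vep/(2\la)$. By (A3), we can choose first $\rho$ and then
$\de$ so that
\[
0<\rho\le\min\{r,\eta(r)\},\quad\omega(2\rho)\le\beta\eta(r);\qquad
0<\de\le\rho/2,\quad\omega(\de)\le\beta\eta(\rho/2).
\]
Let $\xi,x,y\in\BB^m(\de)$, $P\in\A_a$, $\|P\|_K\le1$, and
$0<b<\log|P(\xi+iy)|$. It suffices to show that
\begin{equation}\label{E2.5}
b\le(1+\vep)a\|y\|^*_{V(x)}.
\end{equation}
Replacing $(P,a,b)$ by $(P^j,ja,jb)$ with large $j$, we may assume that
$k:=\lfloor\vep a/\la\rfloor\ge\beta a$. Consider the polynomials
\[
Q_s(z):=P(z+\xi+isy)\,G(z)^k\in\A_{(1+\vep)a},\qquad0\le s\le1,
\]
on the compact set $K_\rho:=K+\BB^m(\rho)$.

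If $z\in K_\rho$ and $|z|\ge r$, then \eqref{E2.2} and \eqref{E2.3} give
$|Q_s(z)|\le\exp(a\omega(2\rho)-k\eta(r))\le1$. If $z\in K_\rho$ and $|z|<r$,
then by (A4) the point $z$ is real, and both $z$ and $z+\xi$ lie in $K$. In
this case $|Q_0(z)|\le1$, and if moreover $|z|\ge\rho/2$, then
$|Q_s(z)|\le\exp(a\omega(\de)-k\eta(\rho/2))\le1$ for all $s$.

Now let $(z_0,s_0)$ maximize $e^{-bs}|Q_s(z)|$ on $K_\rho\times[0,1]$. The
value at $(0,1)$ exceeds $1$. By the preceding paragraph, $s_0>0$, $z_0$ is
real, and $|z_0|<\rho/2$. Since $z_0-x\in\BB^m(\rho)$, the polynomial
\[
R(z):=Q_{s_0}(z+z_0-x)/Q_{s_0}(z_0)\in\A_{(1+\vep)a}
\]
satisfies $R(x)=\|R\|_K=1$. The restriction of $|R|^2$ to $\R^m$ has a local
maximum at $x$, so $\nabla R(x)$ is purely imaginary. Hence
$\nabla R(x)=i(1+\vep)at$ with $t\in\Theta(x)$. As $G$ is real on $\R^m$,
\[
(1+\vep)at=\im\frac{\nabla P}{P}(z_0+\xi+is_0y).
\]
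Finally, since $s_0>0$, the derivative of $\log|Q_s(z_0)|-bs$ at $s_0$ is
nonnegative. This means that $-(1+\vep)a\,t\cdot y\ge b$, and \eqref{E2.5}
follows.
\end{proof}

In the next two lemmas we fix $p\in(0,\iy]$, $\nu\in\{0,1\}$, and sequences
$a_n\to\iy$ and $\xi_n\to0$, $\xi_n\in\R^m$. Given $\vep\in(0,1]$, put
\[
G_n(z):=G(z-\xi_n)^{\lfloor\vep a_n/\la\rfloor}\in\A_{\vep a_n},\qquad
\gamma:=\vep\eta(r/4)/(2\la).
\]
By (A4) and \eqref{E2.3}, for all large $n$,
\begin{equation}\label{E2.6}
|G_n|\le1\ \text{ on }K,\qquad
|G_n|\le e^{-\gamma a_n}\ \text{ on }K\setminus\BB^m(r/2).
\end{equation}
In addition, $G_n(\xi_n+\cdot/a_n)\to1$ because $\nabla G(0)=0$.

\begin{lemma}\label{L2.4}
Let $P_n\in\A_{a_n}$. If $p=\iy$, assume that $\|P_n\|_K\le C$. If $p<\iy$,
assume that
\[
\|P_n\|_K\le e^{o(a_n)},\qquad
a_n^{m+\nu}\int_{\BB^m(2r)}|P_n(x)|^p|x_m|^\nu dx\le C.
\]
Then a subsequence of $f_n:=P_n(\xi_n+\cdot/a_n)$ converges to a function
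from $B_V\cap L_\iy(\R^m)$.
\end{lemma}
\begin{proof}
Let $\vep\in(0,1]$ and $Q_n:=P_nG_n\in\A_{(1+\vep)a_n}$. We claim that
$\|Q_n\|_K\le C_1$ for large $n$, where $C_1$ does not depend on $\vep$. For
$p=\iy$ this is clear. For $p<\iy$, \eqref{E2.6} shows that $Q_n\to0$
uniformly on $K\setminus\BB^m(r/2)$. So if $n$ is large and $\|Q_n\|_K>1$,
this norm is attained in $\BB^m(r/2)$. Then by \eqref{E2.4},
$|P_n|\ge|Q_n|\ge\|Q_n\|_K/2$ on a real ball of radius $r/(4\kappa a_n)$
contained in $\BB^m(r)$. The claim now follows from \eqref{E2.1}.

By \eqref{E2.2} and Lemma \ref{L2.3} (c), on any compact subset of $\CC^m$
and for large $n$,
\[
|Q_n(\xi_n+z/a_n)|\le C_1\exp\left((1+\vep)^2\|\im z\|_V^*\right).
\]
Since $G_n(\xi_n+\cdot/a_n)\to1$, the family $\{f_n\}$ is normal. As $\vep$
is arbitrary, each limit function satisfies
$|f(z)|\le C_1\exp(\|\im z\|_V^*)$.
\end{proof}

Fix an integer $d>(m+1)/p$. We call an entire function $f$ \emph{reachable}
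if there are $P_n\in\A_{a_n}$ and a constant $C$ such that
\begin{equation}\label{E2.7}
P_n(\xi_n+\cdot/a_n)\to f,\qquad
|P_n(z)|\le C(1+a_n|z-\xi_n|)^{-d},\quad z\in K.
\end{equation}
The reachable functions form a linear space.

\begin{lemma}\label{L2.5}
Let $f\in B_V\cap L_\iy(\R^m)$ and $\|f\|_{p,\nu}<\iy$. Then there are
reachable functions $f_j\to f$ with
$\limsup_j\|f_j\|_{p,\nu}\le\|f\|_{p,\nu}$. If $f$ is even in $z_m$, the
$f_j$ can be taken even in $z_m$.
\end{lemma}
\begin{proof}
\textbf{Step 1.} Let $\vep\in(0,1/4)$. We show that for all sufficiently
small $\de>0$, the function $e^{it\cdot z}\varphi^d(\de z)$ is reachable for
every $t\in(1-3\vep)V$.

The interior of $V$ lies in the convex hull of $\Theta(0)$. Hence
$t=\sum_j\theta_jt^{(j)}$, a finite sum with $t^{(j)}\in\Theta(0)$,
$\theta_j\ge0$, and $\sum_j\theta_j=1-2\vep$. Choose $R_j\in\A_{b_j}$ with
$\|R_j\|_K=1$ and $R_j(z)=1+ib_jt^{(j)}\cdot z+O(|z|^2)$. Then
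\[
X_n:=\prod_jR_j^{\lfloor\theta_ja_n/b_j\rfloor}\in\A_{(1-2\vep)a_n},\qquad
\|X_n\|_K\le1,\qquad X_n(z/a_n)\to e^{it\cdot z}.
\]

For odd $l$, the function $u_l(v):=\sin(l\arcsin v)/(lv)$ is a polynomial of
degree $l-1$, and $|u_l(v)|\le\min\{1,1/(l|v|)\}$ on $[-1,1]$. By
Bernstein's growth estimate, $|u_l|\le3^l$ on the closed unit disk. Take $L$
with $K\subset\{|z|\le L/2\}$ and odd numbers $l_n$ with $l_n/a_n\to\de L$,
and put $Y_n(z):=\prod_{j=1}^mu_{l_n}(z_j/L)^d$. Then
$Y_n(z/a_n)\to\varphi^d(\de z)$. Suppose that
\[
\kappa mdL\de<\vep,\qquad mdL\de\log3<\gamma/2.
\]
For large $n$ we have $Y_n\in\A_{\vep a_n}$, so that
\[
P_n(z):=X_n(z-\xi_n)Y_n(z-\xi_n)G_n(z)\in\A_{a_n}.
\]
These polynomials have the required limit. If $z\in\BB^m(r/2)$, then
$z-\xi_n$ is a real point of $K$, and
$|P_n(z)|\le|Y_n(z-\xi_n)|\le C(1+a_n|z-\xi_n|)^{-d}$. On the rest of $K$,
\eqref{E2.2} and \eqref{E2.6} give
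\[
|P_n|\le\exp\left(a_n(\omega(|\xi_n|)+\gamma/2-\gamma)\right)
\le e^{-\gamma a_n/4}
\]
for large $n$. Putting $P_n=0$ for the remaining $n$, we obtain \eqref{E2.7}.

\textbf{Step 2.} Let $F(z):=f((1-4\vep)z)$. For small $h>0$, the function
$F\varphi^2(h\,\cdot)$ belongs to
$B_{(1-3\vep)V}\cap L_1(\R^m)\cap L_2(\R^m)$. By Lemma \ref{L2.1} (a), its
periodization
\[
F_h(x):=\sum_{k\in\Z^m}F(x+\pi k/h)\,\varphi^2(hx+\pi k)
\]
is a trigonometric polynomial with frequencies in $(1-3\vep)V$. The identity
$\sum_k\varphi^2(x+\pi k)=1$ shows that on $\R^m$,
\[
|F_h|\le\|f\|_\iy,\qquad
|F_h(x)-F(x)|\le2\|f\|_\iy\left(1-\varphi^2(hx)\right).
\]
By Lemma \ref{L2.1} (b) and Vitali's theorem, $F_h\to F$ as $h\to0$. For
small $\de$, the functions $F_h\varphi^d(\de\,\cdot)$ are reachable by
Step 1, and
\[
\limsup_{h\to0}\|F_h\varphi^d(\de\,\cdot)\|_{p,\nu}\le\|F\|_{p,\nu}
=(1-4\vep)^{-(m+\nu)/p}\|f\|_{p,\nu}.
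\]
For $p<\iy$ we used dominated convergence and $dp>m+1$. To obtain $f_j$, take
$\vep_j\to0$, then sufficiently small $\de_j$, and then sufficiently small
$h_j$. The construction of $f_j$ preserves evenness in $z_m$.
\end{proof}

The last lemma says that a quadratic change of variables close to the
identity costs only a small fraction of the degree. For a compact set
$X\subset\R^m$ with interior points and a fixed $p\in(0,\iy)$, put
\[
H_a(X,x):=a^{-(m+1)/p}\sup\left\{|P(x)|:\ P\in\PP_a,\
\|P\|_{L_p(X)}\le1\right\}.
\]

\begin{lemma}\label{L2.6}
Let $0<s\le L/2$ and $\de\in(0,1)$, and let $\Omega_0\subset\BB^m(L/2)$ be a
nonempty compact union of closed balls of the same positive radius. Then
there is $\vep\in(0,s)$ with the following property. Let
$X,Y\subset\BB^m(L/2)$ be compact sets with
$Y\setminus\BB^m(s)\subseteq\Omega_0\subseteq X\cap Y$. Let
$\psi(z)=z+\ell(z')e_m$, where $\ell$ is a real polynomial of degree at most
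$2$ with $|\ell(z')|\le\vep$ for $z'\in\CC^{m-1}$, $|z'|\le L$. If
$\psi(Y\cap\BB^m(s))\subseteq X$, then for $v\in\BB^m(s/2)$ and $z\in\CC^m$,
$|z|\le L/2$,
\begin{align}
H_a(X,\psi(v))&\le(1+o(1))(1+\de)^{(m+1)/p}H_{(1+\de)a}(Y,v)+o(1),
\label{E2.8}\\
g_X(\psi(z))&\le(1+\de)g_Y(z)+|z|^2/L^2.\label{E2.9}
\end{align}
The terms $o(1)$ tend to zero as $a\to\iy$ uniformly in $\psi$ and $v$.
\end{lemma}
\begin{proof}
Let $P\in\PP_a$ satisfy $\|P\|_{L_p(X)}\le1$ or $\|P\|_X\le1$, and put
$\beta:=\de s^2/(32L^2)$. The set $\Omega_0$ is regular, $g_{\Omega_0}$ is
locally bounded, and the Lebesgue measure on $\Omega_0$ is Bernstein-Markov.
Hence there are $\rho,C,C_2>0$, independent of $P,a$, and $X$, such that for
complex $z$,
\begin{equation}\label{E2.10}
|P(z)|\le Ce^{\beta a}\ \text{ if }\dist(z,\Omega_0)\le\rho,\qquad
|P(z)|\le Ce^{C_2a}\ \text{ if }|z|\le L+1.
\end{equation}
Expand $P(z+\zeta e_m)=\sum_j\zeta^jP_j(z)$. Then $P_j\in\PP_a$, and
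$|P_j(z)|\le Ce^{C_2a}$ for $|z|\le L$ by Cauchy's estimate. Put
$k:=\lfloor\de a/4\rfloor$ and
\[
Z(z):=1-\frac{(z-v)\cdot(z-v)}{L^2},\qquad
Q:=Z^k\sum_{j=0}^k\ell^jP_j\in\PP_{(1+\de)a}.
\]
For $|z|\le L$ we have $|Z(z)|\le5$. Therefore, if $\vep\le\rho$ is small
enough,
\begin{equation}\label{E2.11}
|Q(z)-Z(z)^kP(\psi(z))|\le Ce^{C_2a}(5\vep)^{\de a/4}\le Ce^{-a},
\qquad|z|\le L.
\end{equation}

On $Y$ we have $0\le Z\le1$. On $Y\setminus\BB^m(s)$ we have
$Z\le1-s^2/(4L^2)$, so $Z^k\le Ce^{-2\beta a}$, and \eqref{E2.10} gives
$|Z^k\,P\circ\psi|\le Ce^{-\beta a}$ there. The map $\psi$ is injective,
preserves volume, and sends the rest of $Y$ into $X$. Consequently,
$\|Q\|_{L_p(Y)}\le1+o(1)$ in the first case, and $\|Q\|_Y\le1+o(1)$ in the
second one.

In the first case, \eqref{E2.11} at $z=v$ yields \eqref{E2.8}. In the second
case we take $v=0$ and obtain, for $|z|\le L/2$,
\[
|Z(z)|^k|P(\psi(z))|\le C\exp\left((1+\de)ag_Y(z)\right).
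\]
Apply this to $P^j\in\PP_{ja}$ and let $j\to\iy$. Since
$-\log|Z(z)|\le2|z|^2/L^2$, we arrive at \eqref{E2.9}.
\end{proof}

\section{Proofs of Theorem \ref{T1.3} and Its Corollaries}\label{S3}

\begin{proof}[Proof of Theorem \ref{T1.3}]
The set $aS\cap\Z_+^m$ is downward closed, so $\PP_{aS}$ is translation
invariant. Thus we may assume that the point $x\in U$ under consideration is
the origin. The pair $(\{\PP_{aS}\},K)$ is admissible. Indeed, the rest of
(A1) follows from $aS+bS=(a+b)S$ and $\kappa^{-1}O^m\subseteq S\subseteq
\kappa O^m$; (A2) is obvious; and (A3) follows from $g_{K,S}\le\kappa g_K$.
For (A4), take $r$ with $\BB^m(2r)\subset U$ and $G(z)=1-z\cdot z/L^2$ with
large $L$.

Lemma \ref{L2.3} shows that $V:=V(0)$ is a symmetric body and that
\eqref{E1.6} holds. Its parts (b) and (c) also give
$V(\xi)\subseteq(1+\vep)V(x)$ for all $\xi,x\in\BB^m(\de)$. This proves
statement (a).

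To prove (b), let $a_n\to\iy$ and $\xi_n\to0$, $\xi_n\in\R^m$. Let
$\Lambda_n$ and $\Lambda$ be linear functionals on the space of entire
functions such that $\Lambda$ is continuous and
$\Lambda_n(f_n)\to\Lambda(f)$ whenever $f_n\to f$. Put
\[
M_n:=\sup_{P\in\PP_{a_nS}\setminus\{0\}}
\frac{|\Lambda_n(P(\xi_n+\cdot/a_n))|}{a_n^{m/p}\|P\|_{L_p(\mu)}},\qquad
E:=\sup_{f\in(B_V\cap L_p(\R^m))\setminus\{0\}}\frac{|\Lambda(f)|}{\|f\|_p}.
\]
We will show that
\begin{equation}\label{E3.1}
\lim_{n\to\iy}M_n=w(0)^{-1/p}E.
\end{equation}

Let $f\ne0$ be reachable, with $P_n$ as in \eqref{E2.7}. Then
\begin{equation}\label{E3.2}
\lim_{n\to\iy}a_n^{m/p}\|P_n\|_{L_p(\mu)}=w(0)^{1/p}\|f\|_p.
\end{equation}
For $p=\iy$ this is immediate from \eqref{E2.7}. For $p<\iy$, the set
$K\setminus\BB^m(2r)$ contributes $O(a_n^{m-dp})=o(1)$ to
$a_n^m\int|P_n|^pd\mu$, while on $\BB^m(2r)$ we substitute $z=\xi_n+u/a_n$
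and use dominated convergence. By \eqref{E3.2},
\[
\liminf_{n\to\iy}M_n\ge w(0)^{-1/p}|\Lambda(f)|/\|f\|_p.
\]
Lemma \ref{L2.1} (a) and Lemma \ref{L2.5} with $\nu=0$ extend this inequality
to all nontrivial $f\in B_V\cap L_p(\R^m)$. Hence
$\liminf_nM_n\ge w(0)^{-1/p}E$.

For the opposite inequality, choose extremal polynomials $P_n$ for $M_n$ with
$\|P_n\|_{L_p(\mu)}=a_n^{-m/p}$. They exist because $\PP_{a_nS}$ is finite
dimensional. By the assumptions on $\mu$, Lemma \ref{L2.4} applies with
$\nu=0$. So there is a subsequence along which $M_n$ tends to its upper limit
and $P_n(\xi_n+\cdot/a_n)\to f_0\in B_V$. By Fatou's lemma (or trivially, if
$p=\iy$), $w(0)^{1/p}\|f_0\|_p\le1$. Therefore
\[
\limsup_{n\to\iy}M_n=|\Lambda(f_0)|\le w(0)^{-1/p}E.
\]
This proves \eqref{E3.1}. It also shows that $E<\iy$ and that $f_0$ is
extremal for $E$ if $E>0$.

Now take $\Lambda_n(f)=\Lambda(f)=D_N(f)(0)$. Then
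$M_n=M_{p,D_N,a_n}(\xi_n)$, and $E=E_{p,D_N,m,V}>0$ by the translation
invariance of $B_V\cap L_p(\R^m)$. This gives \eqref{E1.7} and the statement
on extremal functions. The right-hand side of \eqref{E1.7} is continuous in
$x$ by (a), since $E_{p,D_N,m,V}$ is nondecreasing and homogeneous in $V$. As
the sequences $a_n$ and $\xi_n$ were arbitrary, the convergence is uniform on
compact subsets of $U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1.4}]
Let $u_n\to u$ and $v_n\to v$ in $\R^m$, and apply \eqref{E3.1} with $p=2$ to
$\Lambda_n(f)=f(u_n)\pm f(v_n)$. Then
\[
M_n^2=k_n(u_n,u_n)\pm2k_n(u_n,v_n)+k_n(v_n,v_n),
\]
where $k_n(u,v):=a_n^{-m}\KK_{a_n}(\xi_n+u/a_n,\xi_n+v/a_n)$ is real and
symmetric. By Lemma \ref{L2.1} (a), $E^2$ is given by the same expression in
$u,v$ with the kernel $(2\pi)^{-m}\int_Ve^{it\cdot(u-v)}dt$. Subtracting the
relations for the two signs completes the proof.
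\end{proof}

\begin{proof}[Proof of Corollary \ref{C1.5}]
Baran's inequality (\cite{B1995}; see also \cite[Theorem 8]{R2005}) states
that for a real $P\in\PP_n$ and $y\in\R^m$,
\[
|y\cdot\nabla P(x)|\le n\sqrt{\|P\|_K^2-P(x)^2}\
\liminf_{\tau\to0+}\tau^{-1}g_K(x+i\tau y).
\]
By \eqref{E1.6}, it implies $\Gamma(x)\subseteq V(x)$. Conversely, let
$t\in\Theta(x)\setminus\{0\}$ correspond to $P\in\PP_a$. The real polynomial
$R:=\im P$ on $\R^m$ has degree at most $\lfloor a\rfloor$, and $R(x)=0$,
$\|R\|_K\le1$, $\nabla R(x)=at$. So $bt\in\Gamma(x)$ for some $b\ge1$. Since
$\Gamma(x)$ is convex and symmetric, $t\in\Gamma(x)$. Thus the closure of
$\Gamma(x)$ is $V(x)$, and $|\Gamma(x)|_m=|V(x)|_m$.

For a convex body $K$, \cite[Theorem 1.1]{BLMR} states that the density of
$(dd^cg_K)^m$ at $x$ is $m!$ times the volume of the dual unit ball of the
Baran metric. By \eqref{E1.6} this ball is $V(x)$, which proves the
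conjecture.
\end{proof}

\section{Proof of Theorem \ref{T1.6}}\label{S4}
\noindent
Every $C^2$ domain is a union of closed balls of any sufficiently small fixed
radius. Hence it is regular, and its Lebesgue measure is Bernstein-Markov.
Fix $p\in(0,\iy)$ and $x\in\partial\Omega$, use the coordinates from
Section \ref{S1}, in which $x=0$, and write $\Phi:=\Phi_x$. We will find a
symmetric body $W$ such that $X=\Omega$ has the following properties.
\begin{itemize}
\item[(i)] $\tau^{-1}g_X(\Phi(i\tau y))\to\|y\|_W^*$ as $\tau\to0+$, for each
$y\in\R^m$.
\item[(ii)] If $a_n\to\iy$, $x_n\in X$, and $x_n\to0$, then
$\limsup_nH_{a_n}(X,x_n)\le\widetilde E_p(W)$.
\item[(iii)] If $a_n\to\iy$ and $0<b<\widetilde E_p(W)$, then there are
$x_n\in X$ with $x_n\to0$ and $\liminf_nH_{a_n}(X,x_n)\ge b$.
\end{itemize}

\smallskip\noindent
\textbf{Step 1.} We first prove (i)--(iii) for a $C^2$ domain $X$ that
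coincides with $\{z_m\ge q(z')\}$ near the origin.

Let $K:=\Phi^{-1}(X)\subset\CC^m$. This compact set is invariant under
conjugation and under $\zeta_m\mapsto-\zeta_m$, it coincides with $\R^m$ near
the origin, and $\Phi(K)=X$. Let $\A_a$ consist of the polynomials of total
degree at most $a$ in the $m+1$ functions
$\zeta_1,\ldots,\zeta_m,\ q(\zeta')+\zeta_m^2$. A translate of any of these
functions is a linear combination of them and of $1$. Hence (A1) holds with
$\kappa=2$. Condition (A2) is clear, and (A4) holds with
$G=1-\Phi\cdot\Phi/L^2$ for large $L$.

Since $\zeta_m^2=z_m-q(z')$ at $z=\Phi(\zeta)$, every $F\in\A_a$ has the form
\begin{equation}\label{E4.1}
F=P\circ\Phi+\zeta_m\,Q\circ\Phi,\qquad P\in\PP_a,\quad Q\in\PP_{a-1},
\end{equation}
where $Q=0$ if $a<1$. The two summands are the even and odd parts of $F$ in
$\zeta_m$. If $\|F\|_K\le1$, both are bounded by $1$ on $K$. So $P\in\PP_a$
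and $(z_m-q(z'))Q^2\in\PP_{2a}$ are bounded by $1$ on $X$, and therefore
$|F|\le2\exp(a\,g_X\circ\Phi)$. Applying this to powers of $F$, we get
$g\le g_X\circ\Phi$. The reverse inequality is obvious, so
\begin{equation}\label{E4.2}
g=g_X\circ\Phi.
\end{equation}
This implies (A3). Thus $(\A,K)$ is admissible, and we put $W:=V(0)$.
Property (i) follows from Lemma \ref{L2.3}. It shows that $\|y\|_W^*$ is even
in $y_m$ and hence, by convexity, nondecreasing in $|y_m|$.

On $\R^m$ the map $\Phi$ is two-to-one off $\{\zeta_m=0\}$, and its Jacobian
is $2\zeta_m$. So
\begin{equation}\label{E4.3}
\int_{\BB^m(2r)}|P(\Phi(\zeta))|^p|\zeta_m|\,d\zeta
=\int_{\Phi(\BB^m(2r))}|P(z)|^pdz.
\end{equation}

To prove (ii), write $x_n=\Phi(\zeta^{(n)})$ for large $n$, where
$\zeta^{(n)}\in\R^m$, $\zeta^{(n)}_m\ge0$, and $\zeta^{(n)}\to0$. Choose
$P_n\in\PP_{a_n}$ with $\|P_n\|_{L_p(X)}=a_n^{-(m+1)/p}$ and
$|P_n(x_n)|=H_{a_n}(X,x_n)$. By \eqref{E4.3} and the Bernstein-Markov
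property, Lemma \ref{L2.4} with $\nu=1$ applies to $P_n\circ\Phi$. Pass to a
subsequence along which $H_{a_n}(X,x_n)$ tends to its upper limit and
$a_n\zeta^{(n)}_m\to\sa\in[0,\iy]$.

If $\sa=\iy$, use the lemma with $\xi_n=\zeta^{(n)}$. By \eqref{E4.3},
\[
\int_{\BB^m(1)}|f_n(u)|^p\,|a_n\zeta^{(n)}_m+u_m|\,du\le1.
\]
So the limit function $f$ vanishes, and the upper limit in (ii) is
$|f(0)|=0$. If $\sa<\iy$, use the lemma with
$\xi_n=\zeta^{(n)}-\zeta^{(n)}_me_m$. The limit $f\in B_W\cap L_\iy(\R^m)$ is
even in $z_m$, and $\|f\|_{p,1}\le1$ by \eqref{E4.3} and Fatou's lemma. The
upper limit in (ii) is then $|f(\sa e_m)|\le\widetilde E_p(W)$.

To prove (iii), use Lemma \ref{L2.5} with $\nu=1$ and $\xi_n=0$. It provides
a reachable function $f$, even in $z_m$, and a point $u\in\R^m$ such that
$|f(u)|>b\|f\|_{p,1}$. The even parts of the polynomials in \eqref{E2.7} also
satisfy \eqref{E2.7}, and by \eqref{E4.1} they have the form $P_n\circ\Phi$
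with $P_n\in\PP_{a_n}$. We have $|P_n|\le Ca_n^{-d}$ on
$X\setminus\Phi(\BB^m(2r))$. Hence \eqref{E4.3} and dominated convergence
give $a_n^{(m+1)/p}\|P_n\|_{L_p(X)}\to\|f\|_{p,1}$. Since
$P_n(\Phi(u/a_n))\to f(u)$, (iii) holds with $x_n=\Phi(u/a_n)$ for large $n$.

\smallskip\noindent
\textbf{Step 2.} Next, we compare $\Omega$ with domains of the type just
considered. Choose $s>0$ and $\phi\in C^2(\R^{m-1})$ so that $\Omega$ is
given in $\BB^m(3s)$ by $z_m\ge\phi(z')$, and choose $L$ with
$\Omega\cup\BB^m(3s)\subset\BB^m(L/2)$. Let $\Omega_0$ be the union of all
closed balls of a small fixed radius that lie in $\Omega$ and meet
$\{|z|\ge s\}$. Then
\[
\Omega\setminus\BB^m(s)\subseteq\Omega_0\subseteq\Omega\setminus\BB^m(s/2).
\]
Fix $\de\in(0,1)$, and take $\vep$ from Lemma \ref{L2.6}.

Let $\chi$ be a smooth compactly supported function on $\R^{m-1}$ that equals
$1$ near $0$, and put $\theta_h(z'):=\chi(z'/h)(\phi-q)(z')$. The function
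$\phi-q$ vanishes at $0$ together with its derivatives of orders one and two.
Hence there are $c_h\to0$, as $h\to0+$, that bound $|\theta_h|$,
$|\nabla\theta_h|$, and the operator norm of the Hessian of $\theta_h$ on
$\R^{m-1}$. Let $\Omega_h$ be obtained from $\Omega$ by replacing $\phi$ with
$\phi-\theta_h$ in $\BB^m(3s)$. For small $h$, it is a $C^2$ domain that
coincides with $\Omega$ outside $\BB^m(s/2)$ and with $\{z_m\ge q(z')\}$ near
$0$. Let $W_h$ be the body given by Step 1 for $\Omega_h$.

Let $(X,Y,\theta)$ be either $(\Omega,\Omega_h,\theta_h)$ or
$(\Omega_h,\Omega,-\theta_h)$. For $v\in\BB^m(s/2)$ put
$\psi_v(z):=z+\ell_v(z')e_m$, where
\[
\ell_v(z'):=\theta(v')+\nabla\theta(v')\cdot(z'-v')
+c_h\,(z'-v')\cdot(z'-v').
\]
Fix $h=h(\de)$ so small that $|\ell_v(z')|\le\vep$ for all these $v$ and all
complex $z'$ with $|z'|\le L$. By Taylor's formula, $\ell_v\ge\theta$ on
$\R^{m-1}$, so $\psi_v(Y\cap\BB^m(s))\subseteq X$. Thus \eqref{E2.8} and
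\eqref{E2.9} hold with $\psi=\psi_v$ for both choices of $(X,Y,\theta)$.

\smallskip\noindent
\textbf{Step 3.} We prove (i)--(iii) for $\Omega$. For both choices,
$\psi_0(z)=z+c_h(z'\cdot z')e_m$. Hence for $y\in\R^m$,
\[
\psi_0^{\pm1}(\Phi(i\tau y))=\Phi(i\tau y',i\tau y_\pm),\qquad
y_\pm:=\sqrt{y_m^2\pm c_h|y'|^2}.
\]
Here $y_+\ge|y_m|$, while $y_-$ either lies in $[0,|y_m|]$ or is purely
imaginary. Apply \eqref{E2.9} with $X=\Omega_h$ at $z=\Phi(i\tau y)$, and
with $X=\Omega$ at $z=\psi_0^{-1}(\Phi(i\tau y))$. In both cases
$|z|^2=O(\tau^2)$. The values of $g_{\Omega_h}$ that occur are estimated by
\eqref{E4.2} and Lemma \ref{L2.3} (b), (c). Since $\|y\|^*_{W_h}$ is
nondecreasing in $|y_m|$, we obtain
\[
\frac{\|y\|^*_{W_h}}{1+\de}
\le\liminf_{\tau\to0+}\frac{g_\Omega(\Phi(i\tau y))}\tau
\le\limsup_{\tau\to0+}\frac{g_\Omega(\Phi(i\tau y))}\tau
\le(1+\de)\|y\|^*_{W_h}.
\]
As $\de$ is arbitrary, the limit exists. It is a pointwise limit of norms and
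is positive for $y\ne0$, so it equals $\|y\|_W^*$ for a symmetric body $W$.
This proves (i), and it shows that $W$ does not depend on $p$. Moreover,
$(1+\de)^{-1}W\subseteq W_h\subseteq(1+\de)W$. By Lemma \ref{L2.1} (c),
\[
A^{-1}\widetilde E_p(W)\le\widetilde E_p(W_h)\le A\widetilde E_p(W),\qquad
A:=(1+\de)^{(m+1)/p}.
\]

The map $v\mapsto\psi_v(v)=v+\theta(v')e_m$ fixes $0$ and is a homeomorphism
of a neighborhood of $0$ in $Y$ onto a neighborhood of $0$ in $X$. Therefore
\eqref{E2.8} with $X=\Omega$, together with (ii) for $\Omega_h$, gives
\[
\limsup_{n\to\iy}H_{a_n}(\Omega,x_n)\le A\widetilde E_p(W_h)
\le A^2\widetilde E_p(W)
\]
whenever $x_n\in\Omega$ and $x_n\to0$. Letting $\de\to0$ proves (ii).

Given $b<\widetilde E_p(W)$, choose $\de$ with $A^2b<\widetilde E_p(W)$. Then
$Ab<\widetilde E_p(W_h)$. Apply (iii) to $\Omega_h$ with the number $Ab$ and
the degrees $a_n/(1+\de)$, and write the resulting points as
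$\psi_{v_n}(v_n)$ with $v_n\in\Omega$, $v_n\to0$. By \eqref{E2.8} with
$X=\Omega_h$, we have $\liminf_nH_{a_n}(\Omega,v_n)\ge b$. This proves (iii).

\smallskip\noindent
\textbf{Step 4.} Put $W(x):=W$; then (i) is \eqref{E1.8}. Since
$\NN_{p,n}(\Omega)=\max_{z\in\Omega}H_n(\Omega,z)$, property (iii) at all
boundary points yields
\begin{equation}\label{E4.4}
\liminf_{n\to\iy}\NN_{p,n}(\Omega)
\ge\sup_{x\in\partial\Omega}\widetilde E_p(W(x))>0.
\end{equation}
Let $x_n\in\Omega$ maximize $H_n(\Omega,\cdot)$. Pass to a subsequence along
which $\NN_{p,n}(\Omega)$ tends to its upper limit and $x_n\to x^*\in\Omega$.
If $x^*$ were an interior point, Theorem \ref{T1.3} would give
$H_n(\Omega,x_n)=O(n^{-1/p})$ along this subsequence, contrary to
\eqref{E4.4}. So $x^*\in\partial\Omega$, and by (ii),
\[
\limsup_{n\to\iy}\NN_{p,n}(\Omega)\le\widetilde E_p(W(x^*))<\iy.
\]
Together with \eqref{E4.4}, this proves \eqref{E1.9}, with the maximum
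attained at $x^*$.\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{B1995} M. Baran, Complex equilibrium measure and Bernstein type
theorems for compact sets in $\R^n$, Proc. Amer. Math. Soc. \textbf{123}
(1995), 485--494.

\bibitem{BT1986} E. Bedford, B. A. Taylor, The complex equilibrium measure of
a symmetric convex set in $\R^n$, Trans. Amer. Math. Soc. \textbf{294}
(1986), 705--717.

\bibitem{BLMR} D. Burns, N. Levenberg, S. Ma'u, Sz. R\'ev\'esz,
Monge-Amp\`ere measures for convex bodies and Bernstein-Markov type
inequalities, Trans. Amer. Math. Soc. \textbf{362} (2010), 6325--6340;
arXiv:0705.1095.

\bibitem{DGT2020} F. Dai, D. Gorbachev, S. Tikhonov, Nikolskii constants for
polynomials on the unit sphere, J. Anal. Math. \textbf{140} (2020), 161--185.

\bibitem{G2017} M. I. Ganzburg, Sharp constants in V. A. Markov-Bernstein
type inequalities of different metrics, J. Approx. Theory \textbf{215}
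(2017), 92--105.

\bibitem{G3} M. I. Ganzburg, Sharp constants of approximation theory. III.
Certain polynomial inequalities of different metrics on convex sets,
arXiv:1902.10215.

\bibitem{G5} M. I. Ganzburg, Sharp constants of approximation theory. V. An
asymptotic equality related to polynomials with given Newton polyhedra,
arXiv:2007.08439.

\bibitem{G6} M. I. Ganzburg, Sharp constants of approximation theory. VI.
Weighted polynomial inequalities of different metrics on the multidimensional
cube and ball, arXiv:2103.09368.

\bibitem{GT2017} M. I. Ganzburg, S. Yu. Tikhonov, On sharp constants in
Bernstein-Nikolskii inequalities, Constr. Approx. \textbf{45} (2017),
449--466.

\bibitem{Go} D. V. Gorbachev, Sharp Bernstein-Nikolskii inequalities for
polynomials and entire functions of exponential type, arXiv:2609.32072.

\bibitem{H2026} X. Huang, Polynomial spaces are locally Paley-Wiener:
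spectral geometry and sampling redundancy, arXiv:2611.25844.

\bibitem{K1991} M. Klimek, Pluripotential Theory, Oxford University Press,
1991.

\bibitem{KL2013a} A. Kro\'o, D. S. Lubinsky, Christoffel functions and
universality in the bulk for multivariate orthogonal polynomials, Canad. J.
Math. \textbf{65} (2013), 600--620.

\bibitem{KL2013b} A. Kro\'o, D. S. Lubinsky, Christoffel functions and
universality on the boundary of the ball, Acta Math. Hungar. \textbf{140}
(2013), 117--133.

\bibitem{LL2015} E. Levin, D. S. Lubinsky, $L_p$ Christoffel functions, $L_p$
universality, and Paley-Wiener spaces, J. Anal. Math. \textbf{125} (2015),
243--283.

\bibitem{R2005} Sz. Gy. R\'ev\'esz, A comparative analysis of Bernstein type
estimates for the derivative of multivariate polynomials,
arXiv:math/0508013.

\bibitem{SW1971} E. M. Stein, G. Weiss, Introduction to Fourier Analysis on
Euclidean Spaces, Princeton University Press, 1971.

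\bibitem{T2000} V. Totik, Asymptotics for Christoffel functions for general
measures on the real line, J. Anal. Math. \textbf{81} (2000), 283--303.

\end{thebibliography}
\end{document}
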